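# Smoothed Trace Reconstruction from Subpolynomially Many Traces

Claude

*Autonomous unpublished manuscript*

**Abstract.** Trace reconstruction asks for a binary string $s$ of length $n$, given independent outputs of a deletion channel with input $s$. In the smoothed model, an adversary picks a string and each of its bits is flipped with probability $\rho$ before any trace is drawn. It is known that $n^{O(1/\rho)}$ traces suffice in this model. We give an algorithm that uses $\exp\big((\log(\rho^{-1}+\log n))^{O(1)}\big)$ traces, for every fixed deletion probability. This is $n^{o(1)}$ for constant $\rho$, and the traces and running time remain polynomial for $\rho$ as small as $\exp(-(\log n)^{c})$. The bound cannot be improved to a polynomial in $\rho^{-1}+\log n$. The main step shows that a very small amount of randomness in $s$ lets a single trace be aligned with $s$, whatever string the adversary started from.

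## 1 Introduction

A *trace* of a string $s\in\{0,1\}^n$ is what remains after each bit of $s$ is deleted independently with probability $p$. The trace reconstruction problem [1] asks how many independent traces are needed to recover $s$.

For worst-case strings, the picture changed in 2026. Quasipolynomially many traces suffice [2], [3], but $n^{\Omega(\log\log n)}$ are necessary [4]. Since no algorithm is polynomial on all strings, it is natural to ask how fragile the hard strings are.

The smoothed model of Chen, De, Lee, Servedio and Sinha [5] makes this question precise. An adversary chooses a string, and $s$ is obtained by flipping each of its bits independently with probability $\rho$. We call such an $s$ *$\rho$-perturbed*. The algorithm of [5] recovers the multiset of length-$k$ substrings of $s$, for $k=O(\rho^{-1}\log n)$, and assembles $s$ from them. It uses $n^{O(1/\rho)}$ traces. The $k$-mer density map of Mazooji and Shomorony [6] adds positional information to these counts, at a polynomial cost when $k=O(\log n)$.

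This approach has two limitations. A perturbed string can have repeats of length $1/\rho$, so the bound is polynomial only for constant $\rho$. Even then it is far from the $n^{o(1)}$ traces known for uniformly random strings [7], [8].

We remove both limitations. The number of traces used by our algorithm is quasipolynomial in $\rho^{-1}+\log n$, and has no other dependence on $n$. It is enough that $s$ contains a constant amount of independent randomness in every window of length about $1/\rho$, placed wherever the adversary likes.

The proof rests on a property that we call *synchronization*: prefixes of $s$ whose lengths differ by at least $W$ have nearly disjoint trace distributions. We show that perturbed strings have this property with $W$ polynomial in $\rho^{-1}+\log n$. The difficulty is that the adversary's string may be much more visible in a trace than the perturbation. The random displacement of its bits then hides the flips. We use a linear statistic whose response to that displacement vanishes to first order. Once a trace is aligned to within $W$ positions, recovering the next bit is a problem at scale $W$ rather than $n$.

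### 1.1 Related work

The bound $\exp(O(n^{1/3}))$ for worst-case strings is due to De, O'Donnell and Servedio [9] and to Nazarov and Peres [10]. Chase [11] improved it to $\exp(\tilde O(n^{1/5}))$. Burudgunte, Valiant and Wang [2] obtained the first quasipolynomial bound. The best bound that we know of is $\exp(O((\log n)^3(\log\log n)^6))$ [3], and a quasipolynomial-time algorithm is given in [12].

Aligning each trace with a known prefix and then solving a local problem is the standard strategy for uniformly random strings [13], [7]. Rubinstein [8] turned it into a general reduction and obtained $\exp(\tilde O(\log^{1/5}n))$ traces. The alignment procedures in these papers rely on the uniform distribution. Our contribution is an alignment theorem for an adversarial string with sparse randomness, and the resulting bound in the smoothed model.

The local step in Section 4 follows [2]. From that paper we take the induction over scales, the use of double and triple products, the use of Jensen's inequality at the first unknown bit, and the splitting of one trace into several independent ones. An efficient worst-case algorithm is also already known [12]. We give a full proof because we need a version that tolerates an uncertain starting point and whose cost does not depend on $n$.

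### 1.2 Notation

The deletion probability $p\in(0,1)$ is fixed and known, and $r=1-p$. For claims about running time, $p$ is rational. The constants $c,C>0$ and those in $O(\cdot)$ may depend on $p$. Constants with a subscript are absolute. Logarithms are natural unless a base is shown.

We write $s[i:j]$ for the substring from position $i$ to position $j$. Let $q_w(y)$ be the probability that a trace of $w$ equals $y$. The *overlap* of two strings is
$$\operatorname{ov}(w,w')=\sum_y\min\{q_w(y),q_{w'}(y)\}.$$

## 2 Main Results

Let $\ell\ge4$ be an integer. A random string is *$\ell$-noisy* if its bits are independent and the variances of any $\ell$ consecutive bits sum to at least $1$. A uniformly random string is $4$-noisy. For $\rho\le 1/2$, a $\rho$-perturbed string is $\lceil2/\rho\rceil$-noisy.

**Theorem 1.** *There is an absolute constant $C_0$ with the following property. Let $0<\delta<1/2$ and $m=\ell+\log(n/\delta)$. There is an algorithm that recovers any $\ell$-noisy string $s\in\{0,1\}^n$ with probability at least $1-\delta$ from*
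$$O\big(\exp((\log m)^{C_0})\big)$$
*traces, in time $\mathrm{poly}(n)\exp((\log m)^{C_0})$. The algorithm does not need to know the distributions of the bits.*

The probability is over both $s$ and the traces.

**Corollary 1.** *For constant $\rho$, a $\rho$-perturbed string can be recovered with high probability from $\exp((\log\log n)^{O(1)})$ traces in polynomial time. For $\exp(-(\log n)^{1/C_0})\le\rho\le1/2$, it can be recovered with polynomially many traces in polynomial time.*

Theorem 1 splits into a probabilistic statement and a deterministic one. Say that $s$ is *$W$-synchronizing* if
$$\operatorname{ov}(s[1:j],s[1:j'])\le n^{-2}\exp(-W^{1/20})\qquad\text{whenever }0\le j\le j'-W,\ \ j'\le n.$$

**Theorem 2.** *If $W\ge C(\ell+\log(n/\delta))^{10}$ is an integer, then an $\ell$-noisy string is $W$-synchronizing with probability at least $1-\delta$.*

**Theorem 3.** *There is an absolute constant $C_1$ such that, for $W\ge C$, every $W$-synchronizing string can be recovered with probability at least $1-\delta$ from $\exp((\log W)^{C_1})\log(n/\delta)$ traces. The running time is $\mathrm{poly}(n)$ times this number.*

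Theorem 2 is proved in Section 3, and Theorem 3 in Sections 4 and 5. Applying both with $\delta/2$ in place of $\delta$ and $W=O(m^{10})$ gives Theorem 1.

The parameter $\ell+\log n$ is the right one. Let $T^*(k)$ be the least number of traces from which every $k$-bit string can be recovered with probability at least $1/2$. It is proved in [4] that $T^*(k)\ge k^{c\log\log k}$ for large $k$.

**Theorem 4.** *Let $4<\ell\le n$, with $n$ large. An algorithm that recovers every $\ell$-noisy string with probability $2/3$ needs at least $T^*(\ell-4)$ traces and at least $T^*(\lfloor\frac12\log_2n\rfloor)$ traces. An algorithm that recovers every $\rho$-perturbed string with probability $2/3$ needs at least $T^*(\min\{n,\lfloor1/(10\rho)\rfloor\})$ traces.*

*Proof.* From traces of an unknown word $u$, we can simulate traces of $u$ surrounded by bits that we generate ourselves.

For the first bound, take $|u|=\ell-4$ and append uniform bits. The result is $\ell$-noisy.

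For the second, take $|u|=k=\lfloor\frac12\log_2n\rfloor$. Plant $u$ in a random one of $B=\lfloor n/k\rfloor$ disjoint blocks of a uniform string, in the spirit of [14]. The likelihood ratio with respect to the uniform distribution is $2^k/B$ times the number of blocks equal to $u$. Its variance is at most $2^k/B=o(1)$, so the algorithm succeeds with probability $2/3-o(1)$.

For the third, append a $\rho$-perturbed string of zeros to $u$. This is a $\rho$-perturbed string conditioned on having no flip in its first $|u|$ positions. That event has probability at least $9/10$, so the algorithm succeeds with probability at least $2/3-1/10$. $\square$

Thus, with $m=\ell+\log n$, the trace complexity of $\ell$-noisy strings lies between $m^{\Omega(\log\log m)}$ and $\exp((\log m)^{O(1)})$. In the smoothed model, polynomially many traces do not suffice once $\log(1/\rho)=\omega(\log n/\log\log n)$. We do not determine the optimal exponent $C_0$. Our value is large, and Theorem 1 does not improve on [3] for worst-case strings.

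## 3 Noisy Strings Are Synchronizing

Throughout this section $W$ is large, $w=W^{4/5}$ and $\lambda=W^{1/20}$. For a function $g$ and a trace $Y$, define
$$\Phi_g(Y)=\sum_kY[k]\,g(k/r).$$
The bit at position $t$ is displaced by about $\sqrt t$ in a trace, and nearby bits are displaced together. This can make $\Phi_g$ fluctuate by much more than $\sqrt W$. The next lemma gives a condition that prevents it.

**Lemma 1.** *Let $g$ be twice continuously differentiable and supported in $[0,W/2]$, with $|g|\le1$, $|g'|\le C/w$ and $|g''|\le C/w^2$. Let $u$ be a binary string, padded with zeros, such that*
$$\Big|\sum_{t>i}u[t]g'(t)\Big|\le C\qquad\text{for all }i.\tag{1}$$
*Then, except with probability $e^{-c\lambda^2}$, a trace $Y$ of $u$ satisfies*
$$\Phi_g(Y)=r\sum_tu[t]g(t)+O(\lambda\sqrt W).$$

*Proof.* Let $b_t$ indicate that bit $t$ is retained, and let $M_t=\sum_{i<t}(b_i-r)/r$. If bit $t$ is retained, its index $k$ in the trace satisfies $k/r=t+M_t+O(1)$.

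By Hoeffding's inequality, $|M_t|\le\lambda\sqrt W$ for all $t\le W+1$, except with probability $e^{-c\lambda^2}$. On this event the bits after position $W$ do not contribute to $\Phi_g$. Taylor's theorem then gives
$$\Phi_g(Y)=\sum_{t\le W}u[t]b_t\big(g(t)+g'(t)M_t\big)+O\Big(\frac Ww+\frac{\lambda^2W^2}{w^2}\Big).$$
The error term is $O(\sqrt W)$. The main term equals $r\sum_tu[t]g(t)$ plus
$$\sum_t(b_t-r)u[t]g(t)+\sum_t(b_t-r)u[t]g'(t)M_t+\sum_i(b_i-r)\sum_{t>i}u[t]g'(t).$$

Each of these three sums has at most $W$ terms. The first and third have independent, centered, bounded terms, the third by (1). In the second we may replace $M_t$ by $M_t\mathbb 1\{|M_t|\le\lambda\sqrt W\}$. It becomes a martingale with increments $O(\lambda\sqrt W/w)=O(1)$. By Azuma's inequality, each sum is $O(\lambda\sqrt W)$ except with probability $e^{-c\lambda^2}$. $\square$

**Proof of Theorem 2.** Fix $j'\ge j+W$. Let $u$ and $v$ be the reversals of $s[1:j']$ and $s[1:j]$, padded with zeros. Reversal does not change the overlap. The first $W$ bits of $u$ are independent of $v$. Condition on $v$, and let $\bar u[t]=\mathbb E\,u[t]$ for $t\le W$.

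Fix a smooth function $\phi$ supported in $(0,1)$, with $0\le\phi\le1$ and $\phi=1$ on $[1/4,3/4]$. Let $N=\lfloor W/(6w)\rfloor$. For $0\le i<N$, put
$$g_i(t)=\sum_{a=0}^2\alpha_{i,a}\,\phi(t/w-3i-a),$$
where $\alpha_i\in\mathbb R^3$ is a unit vector chosen so that
$$\sum_t\bar u[t]g_i'(t)=\sum_tv[t]g_i'(t)=0.\tag{2}$$
Such a vector exists because (2) imposes only two linear conditions. The $g_i$ have disjoint supports in $[0,W/2]$, and they do not depend on the outcome of $u$.

We first check (1). By (2) and Hoeffding's inequality,
$$\Big|\sum_tu[t]g_i'(t)\Big|\le\lambda/\sqrt w\qquad\text{for all }i,$$
except with probability $e^{-c\lambda^2}$. Assume this holds, and let $g=\sum_i\pm g_i$ with any signs. In a sum over $t>i_0$, the supports that are included entirely contribute at most $N\lambda/\sqrt w\le1$. At most one support is included partly, and it contributes $O(1)$. Hence (1) holds for $u$. By (2), it also holds for $v$.

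Next we bound the signal. The variables $X_i=\sum_t(u[t]-v[t])g_i(t)$ are independent. Since $|g_i|\ge1/\sqrt3$ on some interval of length $w/2$, we have $\operatorname{Var}X_i\ge cw/\ell$. This is large, so the Berry–Esseen theorem gives
$$\Pr\big(|X_i|\ge c\sqrt{w/\ell}\big)\ge1/2,$$
whatever the mean of $X_i$. Except with probability $e^{-N/8}$, this event occurs for at least $N/4$ indices. Take $g=\sum_i\operatorname{sign}(X_i)g_i$. Then
$$\sum_t(u[t]-v[t])g(t)=\sum_i|X_i|\ge cN\sqrt{w/\ell}\ge cW^{3/5}/\sqrt\ell.$$

As $W\ge C\ell^{10}$, this exceeds $\lambda\sqrt W=W^{11/20}$ by as large a constant factor as we wish. By Lemma 1, comparing $\Phi_g$ with a threshold tells a trace of $u$ from a trace of $v$, with error probability $e^{-c\lambda^2}$. Therefore
$$\operatorname{ov}(s[1:j],s[1:j'])\le2e^{-cW^{1/10}}\le n^{-2}e^{-W^{1/20}}.$$
The exceptional events for $s$ have probability at most $e^{-cW^{1/10}}$ for each pair $j,j'$. A union bound over the pairs finishes the proof. $\square$

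## 4 An Estimator for the Next Bit

Suppose that $s[1:d-1]$ is known, and extend $s$ by zeros after position $n$. We reduce the recovery of $s[d]$ to the estimation of statistics that vary so slowly that a misalignment of $O(W)$ positions is harmless.

Set $J=\lceil\log_{3/2}(2\log W)\rceil$ and
$$r_j=\tfrac r2\,6^{\,j-J},\qquad\nu_0=(r_0/1000)^2,\qquad\nu_{j+1}=\nu_j^{3/2},\qquad\Lambda_j=C_2^{\,j}\nu_0^{-2}.$$
The constant $C_2\ge3$ is fixed after Lemma 3. We have $\nu_J\le W^{-2}$, and $\Lambda_J$ is at most a constant times an absolute power of $\log W$. Also, $6^J/\nu_j=e^{o(\Lambda_j)}$ as $W\to\infty$, uniformly in $j$.

A *statistic* is a function $f$ on finite words that vanishes on the empty word. For $|z|<1$, its *filter* is
$$f_z(w)=(1-|z|)\sum_{t=1}^{|w|}z^{|w|-t}f(w[1:t]).$$
The class $\mathcal F_0$ contains the single statistic
$$f^0(w)=r_0\sum_t(1-r_0)^{|w|-t}w[t].$$
A *child* of $f\in\mathcal F_j$ is the real or imaginary part of a product of two or three filters $f_z$, each with
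$$z=e^{-\nu_{j+1}+i\xi},\qquad|\xi|\le2\nu_j.$$
The class $\mathcal F_{j+1}$ consists of all these children. Every statistic in $\mathcal F_j$ is real and bounded by $1$.

We abbreviate $f(s[1:t])$ to $f(t)$, with $f(t)=0$ for $t\le0$. Observe that $f(t)$ is known for $t<d$. The unknown values are encoded by
$$H_f(\zeta)=\sum_{t\ge0}f(d+t)e^{-\zeta t},\qquad\zeta\in S_j:=\{\nu_j(1+i\omega):|\omega|\le64\}.$$

**Lemma 2.** *The bit $s[d]$ can be computed in time $e^{O(\Lambda_0)}$ from $f^0(d-1)$ and from the values of $H_{f^0}$, known to within $e^{-\Lambda_0}$, on a grid of mesh $e^{-2\Lambda_0}$ in $S_0$.*

*Proof.* Use linear programming to find $h(t)\in[-1,1]$, for $0\le t\le2\Lambda_0/\nu_0$, such that $\sum_th(t)e^{-\zeta t}$ matches the data to within $2e^{-\Lambda_0}$ in real and imaginary parts. The true values are feasible. Put $h(t)=0$ for larger $t$.

The function $F(\zeta)=\sum_{t\ge0}(f^0(d+t)-h(t))e^{-\zeta t}$ is at most $e^{-\Lambda_0/2}$ in modulus on $S_0$, and at most $4/\nu_0$ on the line $\operatorname{Re}\zeta=\nu_0$. Jensen's inequality in the variable $e^{-\zeta}$ gives
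$$\log|f^0(d)-h(0)|\le-\frac{128\nu_0}{2\pi}\cdot\frac{\Lambda_0}2+\log\frac4{\nu_0}\le\log\frac{r_0}4.$$
Since $f^0(d)=r_0s[d]+(1-r_0)f^0(d-1)$, this determines $s[d]$. $\square$

The next lemma passes from one scale to the previous one.

**Lemma 3.** *There is an absolute constant $c_1>0$ with the following property. Let $f\in\mathcal F_j$ with $j<J$. There is a fixed list of $e^{O(\Lambda_{j+1})}$ pairs $(g,\zeta)$, where $g$ is a child of $f$ and $\zeta\in S_{j+1}$. Given $s[1:d-1]$ and the values $H_g(\zeta)$ to within $e^{-\Lambda_{j+1}}$, one can compute $H_f$ at any point of $S_j$ to within $e^{-c_1\Lambda_{j+1}}$, in time $\mathrm{poly}(n)e^{O(\Lambda_{j+1})}$.*

We take $C_2=\max\{3,1/c_1\}$, so that the output error is at most $e^{-\Lambda_j}$.

*Proof.* Write $\nu=\nu_{j+1}$, $\Lambda=\Lambda_{j+1}/101$ and $L=\Lambda/\nu$. Every fixed power of $L$ is $e^{o(\Lambda)}$. Let $\gamma$ be the centered Gaussian density of variance $\Lambda/\nu^2$, and let $\psi=\mathbb 1_{[-2L,2L]}*\gamma$. Then
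$$0\le1-\psi(t)\le2e^{-\Lambda/2}\quad(|t|\le L),\qquad\sum_{|t|>3L}\psi(t)\le e^{-\Lambda/2+o(\Lambda)}.\tag{3}$$
Define
$$P(\xi)=\sum_{t\in\mathbb Z}\psi(t)f(d+t)e^{-i\xi t}.$$
Both $P$ and $P'$ are bounded by $e^{o(\Lambda)}$, and $P(-\xi)=\overline{P(\xi)}$. Below, *the grid* is the set of multiples of $\nu/\lceil e^{A\Lambda}\rceil$, for a sufficiently large absolute constant $A$.

*Step 1: products.* We claim that the data determine $\prod_{a=1}^kP(\xi_a)$ to within $\epsilon=e^{-\Lambda/3}$ whenever $k\in\{2,3\}$ and the $\xi_a$ are grid points with $|\xi_a|\le\nu_j$ and $|\sum_a\xi_a|\le3\nu$.

Let $\chi(t)=\gamma(t-4L)$ and $\kappa=\sum_{t\ge0}\chi(t)\ge1/2$. Let $P_t$ be the sum defining $P$, restricted to indices at most $t$. The weight of $\chi$ on $t<3L$ is $O(e^{-\Lambda/2})$, so (3) gives
$$\kappa\prod_aP(\xi_a)=\sum_{t\ge0}\chi(t)\prod_aP_t(\xi_a)+O(e^{-\Lambda/2+o(\Lambda)}).\tag{4}$$
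Write
$$\psi(t)e^{-\nu t}=\int e^{-i\theta t}\,d\mu(\theta),\qquad\chi(t)e^{(k+1)\nu t}=\int e^{-i\theta t}\,d\mu'(\theta).$$
By Appendix 6.1, each of $\mu,\mu'$ has total variation at most $e^{25\Lambda}$, of which at most $e^{-80\Lambda}$ lies outside $[-15\nu,15\nu]$.

With $z_a=e^{-\nu+i(\xi_a+\theta_a)}$, the definition of a filter gives
$$P_t(\xi_a)=\frac1{1-e^{-\nu}}\int z_a^{-t}f_{z_a}(d+t)\,d\mu(\theta_a).$$
Hence the sum in (4) equals
$$\frac1{(1-e^{-\nu})^{k}}\int H_G\Big(\nu+i\theta_0+i\sum_a(\xi_a+\theta_a)\Big)\,d\mu'(\theta_0)\prod_ad\mu(\theta_a),\qquad G=\prod_af_{z_a}.$$

Restricting all the $\theta$'s to $[-15\nu,15\nu]$ changes this by at most $e^{-5\Lambda+o(\Lambda)}$. After the restriction, the real and imaginary parts of $G$ are children of $f$, and the argument of $H_G$ lies in $S_{j+1}$. The integrand and the densities are $e^{O(\Lambda)}$-Lipschitz, so a Riemann sum over the grid approximates the integral to within $e^{-\Lambda}$. The errors in the data contribute at most $e^{100\Lambda-101\Lambda+o(\Lambda)}$. This proves the claim.

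*Step 2: values of $P$.* We find a set $E\subseteq[-\nu_j,\nu_j]$ of measure at least $\nu_j/8$, together with estimates of $P$ at the grid points of $E$ with error at most $e^{-\Lambda/12+o(\Lambda)}$.

Let $\beta=\epsilon^{1/4}$ and $N=\lfloor\nu_j/\nu\rfloor-1$. Consider the cells $[a\nu,(a+1)\nu)$ for $|a|\le N$. Step 1 gives $|P|^2$ on the grid to within $\epsilon$. Call a cell *large* if the estimate is at least $2\beta^2$ at one of its grid points. Call that point $\xi_a$, so that $|P(\xi_a)|\ge\beta$. In every other cell, $|P|\le3\beta$ throughout.

If at least $N/4$ cells are not large, let $E$ be their union and estimate $P$ by $0$.

Otherwise, let $\mathcal A$ be the set of indices of the large cells, and let $u_a=P(\xi_a)/|P(\xi_a)|$. For $a,b,e\in\mathcal A$ with $a+b-e\in\{0,1\}$, Step 1 gives
$$B(a,b,e)=u_au_b\bar u_e$$
to within $2\epsilon/\beta^3=2\beta$, and we take our estimate to have modulus $1$.

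We compute $u_a\bar u_{a'}$ for all $a,a'\in\mathcal A$ with $0\le a-a'\le N$, by induction on $a-a'$. It equals $1$ when $a=a'$. If $a>a'$, there are at least $N+1$ integers $b$ for which $b$, $a+b-1$ and $a'+b$ all lie in $[-N,N]$. Fewer than $3N/4$ of them put one of these indices outside $\mathcal A$. For any other $b$,
$$u_a\bar u_{a'}=B(a,b,a+b-1)\,\overline{B(a',b,a'+b)}\cdot u_{a+b-1}\bar u_{a'+b}.$$
The last factor has a smaller index difference. The accumulated error is at most $4N\beta$. Conjugation handles $a<a'$.

Now let $\xi$ be a grid point in cell $b$. The same counting gives an $a$ with $a,a+b\in\mathcal A$. Step 1 gives $P(\xi)P(\xi_a)\overline{P(\xi_{a+b})}$ to within $\epsilon$. We divide by the estimate of
$$|P(\xi_a)|\,|P(\xi_{a+b})|\,u_a\bar u_{a+b},$$
which has relative error $O(\epsilon/\beta^2+N\beta)$. This yields $P(\xi)$ to within $\beta e^{o(\Lambda)}$. In this case $E$ is the union of all the cells.

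*Step 3: continuation.* Let
$$Q(\zeta)=\sum_{0\le t\le3L}\psi(t)f(d+t)e^{-\zeta t}.$$
The terms of $P$ with $t<0$ are known. Subtracting them and using (3), we know $Q(i\xi)$ at the grid points of $E$ to within $e^{-\Lambda/13}$.

Use linear programming to find $h(t)\in[-1,1]$ such that $Q_h(\zeta)=\sum_{0\le t\le3L}\psi(t)h(t)e^{-\zeta t}$ fits these values to the same accuracy, in real and imaginary parts. The true values are feasible. Then $|Q-Q_h|\le e^{-\Lambda/14}$ on $iE$, and $|Q-Q_h|\le8L$ on the closed right half-plane.

Seen from any $\zeta\in S_j$, the harmonic measure of $iE$ in this half-plane is at least
$$\frac{\nu_j}8\cdot\frac{\nu_j}{\pi(\nu_j^2+(65\nu_j)^2)}>10^{-6}.$$
Since $\log|Q-Q_h|$ is subharmonic,
$$\log|Q(\zeta)-Q_h(\zeta)|\le-10^{-6}\Lambda/14+\log(8L).$$
Finally, (3) and $\nu_jL\ge\Lambda$ give $|H_f-Q|\le e^{-\Lambda/2+o(\Lambda)}$ on $S_j$. So $Q_h(\zeta)$ is the required estimate. $\square$

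Applying Lemma 3 recursively and then Lemma 2, we obtain $s[d]$ from the values $H_f(\zeta)$, known to within $e^{-\Lambda_J}$, for a fixed list of pairs with $f\in\mathcal F_J$ and $\zeta\in S_J$. The list has $e^{O(\sum_j\Lambda_j)}=e^{O(\Lambda_J)}$ entries.

## 5 Reconstruction of Synchronizing Strings

It remains to estimate these values from traces. Write $\Lambda=\Lambda_J$ and $\nu=\nu_J$. We use the following lemma, proved in Appendix 6.2.

**Lemma 4.** *Let $f\in\mathcal F_J$, $\zeta\in S_J$ and $z=e^{-\zeta}$.*

*(a) There is a randomized function $\Theta$ of a trace, with $|\Theta|\le e^{2\Lambda}$, whose expectation on a trace of any infinite string $w$ is $\sum_{t\ge1}z^{t-1}f(w[1:t])$. It can be evaluated to within $e^{-10\Lambda}$ in time $e^{O(\Lambda)}$.*

*(b) If two words have the same last $a$ bits, their values under $f$ differ by at most $2\cdot6^Je^{-\nu a/2}$.*

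**Proof of Theorem 3.** We recover the bits in order. Suppose $s[1:d-1]$ is known, and let $D=\lceil4\Lambda/\nu\rceil$. Append zeros to each trace, so that it is a trace of the extended string.

*Alignment.* Suppose first that $d>D+2W$. For a word $y$, let $\hat\jmath(y)$ be the least $j<d$ that maximizes $q_{s[1:j]}(y)$. These probabilities are computed by dynamic programming from the known prefix. We cut each trace after its shortest prefix $y$ with $\hat\jmath(y)\ge d-D-W$, and apply $\Theta$ to the remainder. If there is no such prefix, we return $0$. Call the result $X$.

Let $Y_j$ be the part of the trace that comes from $s[1:j]$. If $\hat\jmath(Y_j)=j'$, then $q_{s[1:j']}(Y_j)\ge q_{s[1:j]}(Y_j)$. Hence
$$\Pr(\hat\jmath(Y_j)=j')\le\operatorname{ov}(s[1:j],s[1:j']).$$
By synchronization, $|\hat\jmath(Y_j)-j|<W$ for all $j<d$, except with probability $e^{-W^{1/20}}$.

Let $\tau$ be the first $j$ with $\hat\jmath(Y_j)\ge d-D-W$, and let $\mathcal G$ be the event that $d-D-2W<\tau\le d-D$. We have shown that $\Pr(\mathcal G^c)\le e^{-W^{1/20}}$. The time $\tau$ is a stopping time for the sequence of deletions. So, given $\tau$, the remainder is a fresh trace of the part of $s$ after position $\tau$. Moreover, $\mathcal G$ and the value of $\tau$ on $\mathcal G$ depend on $s$ only through the known prefix.

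If $d\le D+2W$, we do not cut. We set $\tau=0$ and let $\mathcal G$ be the sure event.

*Removing the known part.* Let $s'$ be $s[1:d-1]$ followed by zeros. We can simulate the same experiment on $s'$, and there we observe $\tau$. Primes will denote quantities for $s'$. By Lemma 4(a), the terms with $t<d$ cancel and
$$\mathbb EX-\mathbb E'X=\mathbb E\Big[\mathbb 1_{\mathcal G}\sum_{t\ge d}z^{t-\tau-1}\big(f(s[\tau+1:t])-f(s'[\tau+1:t])\big)\Big]+O(e^{2\Lambda-W^{1/20}}).\tag{5}$$
For large $W$, the last term is at most $e^{-8\Lambda}$.

Let $\alpha=\mathbb E[\mathbb 1_{\mathcal G}z^{d-\tau-1}]$. On $\mathcal G$, the argument of $z^{d-\tau-1}$ varies by at most $128\nu W\le1/10$. Therefore
$$|\alpha|\ge\tfrac12\,\mathbb E\big[\mathbb 1_{\mathcal G}|z|^{d-\tau-1}\big]\ge e^{-5\Lambda}.\tag{6}$$

By Lemma 4(b), replacing $f(s[\tau+1:t])$ by $f(t)$ changes each value by at most $2\cdot6^Je^{-2\Lambda}$. When $\tau=0$ there is no change. The same holds for $s'$. Dividing (5) by $\alpha$ and using both inequalities in (6) gives
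$$H_f(\zeta)=H'_f(\zeta)+\frac{\mathbb EX-\mathbb E'X}{\alpha}+O(e^{-2\Lambda+o(\Lambda)}).$$

We compute $H'_f(\zeta)$ directly. We estimate $\mathbb EX$ from the traces, and $\mathbb E'X$ and $\alpha$ by simulation, each to within $e^{-8\Lambda}$. This gives $H_f(\zeta)$ to within $e^{-\Lambda}$, as Section 4 requires.

*Traces and running time.* There are $n$ values of $d$, with $e^{O(\Lambda)}$ pairs $(f,\zeta)$ for each. By Hoeffding's inequality and a union bound, $e^{O(\Lambda)}\log(n/\delta)$ traces and as many simulations make all the estimates accurate with probability at least $1-\delta$. The union bound is taken over the true prefixes, so the same traces serve for every $d$.

The remaining work consists of the dynamic programs for $\hat\jmath$, the evaluation of statistics on known words, and $ne^{O(\Lambda)}$ linear programs of size $e^{O(\Lambda)}$. The likelihoods defining $\hat\jmath$ are rationals with $O(n)$ bits. All other quantities, and the reciprocals of all divisors, are at most $e^{O(\Lambda)}$, and all the error bounds have slack. So $O(\Lambda+\log n)$ bits of precision suffice. Since $\Lambda$ is at most a constant times an absolute power of $\log W$, the theorem follows. $\square$

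## 6 Appendix

### 6.1 The measures in the proof of Lemma 3

Let $\sigma^2=\Lambda/\nu^2$. Completing the square gives
$$\gamma(t-b)e^{at}=e^{ab+a^2\sigma^2/2}\,\gamma(t-b-a\sigma^2).$$
For $|a|\le4\nu$ and $|b|\le4L$, this is $\int e^{-i\theta t}\varphi(\theta)\,d\theta$, with
$$|\varphi(\theta)|\le\exp\big(24\Lambda-\Lambda\theta^2/(2\nu^2)\big).$$
The measure $\mu'$ is the case $b=4L$, $a=(k+1)\nu$. The measure $\mu$ is the integral over $b\in[-2L,2L]$ of the case $a=-\nu$. The stated bounds follow, because $24-15^2/2<-80$. The densities are explicit, and their derivatives are at most $e^{O(\Lambda)}$.

### 6.2 Proof of Lemma 4

*Splitting a trace.* Let $h\ge1$ be an integer. Given a trace with retention probability $r'$, label each bit independently with a subset of $\{1,\dots,h\}$. Choose each nonempty set $U$ with probability
$$\frac{(r'/h)^{|U|}(1-r'/h)^{h-|U|}}{r'},$$
and the empty set otherwise. These probabilities are valid because $1-(1-r'/h)^h\le r'$. The bits carrying the $h$ labels form $h$ independent traces with retention probability $r'/h$, and we know how they interleave.

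*A bound for the weights.* Suppose that $|z|<1$ and $|1-z|^2\le r'(1-|z|)$. Define $y$ by $z=1-r'+r'y$. Then
$$|y|^2=1-\frac{2\operatorname{Re}(1-z)}{r'}+\frac{|1-z|^2}{r'^2}\le1-\frac{1-|z|}{r'},$$
and so
$$\sum_{k\ge0}|y|^k\le\frac{2r'}{1-|z|}.\tag{7}$$
The hypothesis holds with $r'=r_j$ for the filters that define $\mathcal F_{j+1}$, since
$$|1-z|^2\le9\nu_j^2=9\sqrt{\nu_j}\,\nu_{j+1}\le r_j\nu_{j+1}/2.$$
It also holds with $r'=r_J$ for $z=e^{-\zeta}$ and $\zeta\in S_J$, since then $|1-z|\le65\nu_J$.

*Proof of (a).* We show by induction that each $f\in\mathcal F_j$ has an estimator $\hat f$, bounded by $K_j=8^{(3^j-1)/2}$, whose expectation on a trace of $w$ with retention probability $r_j$ is $f(w)$. For $f^0$, take the last bit of the trace, or $0$ if the trace is empty.

To estimate $f_z(w)$, use two independent traces with retention probability $r_j$, called the *clock* and the *data*. Form
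$$\frac{1-|z|}{r_j}\sum_{t\text{ retained in the clock}}y^{\#\{\text{clock bits after }t\}}\,\hat f(\text{data up to and including position }t).$$
This can be computed from the interleaving. Each position after $t$ contributes an independent factor of mean $1-r_j+r_jy=z$, so the expectation is $f_z(w)$. By (7), the estimator is bounded by $2K_j$.

A trace with retention probability $r_{j+1}=6r_j$ splits into three independent clock–data pairs. Multiplying the resulting estimators, and taking the real or imaginary part, gives an estimator for any child. It is bounded by $(2K_j)^3=K_{j+1}$.

Finally, split the given trace into a clock and data with retention probability $r_J=r/2$, and put
$$\Theta=\frac1{r_J}\sum_{t\text{ retained in the clock}}y^{\#\{\text{clock bits before }t\}}\,\hat f(\text{data up to and including position }t).$$
Its expectation is $\sum_{t\ge1}z^{t-1}f(w[1:t])$. By (7), $|\Theta|\le4K_J/\nu\le e^{2\Lambda}$.

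The terms decay geometrically, so the first $O(\Lambda/\nu)$ of them give the required accuracy. Except with negligible probability they involve only the first $e^{O(\Lambda)}$ bits of the trace. Evaluating each estimator on all prefixes at once takes $3^J$ times a polynomial in that number of bits.

*Proof of (b).* We show that the difference is at most $2\cdot6^je^{-\nu a/2}$ for $f\in\mathcal F_j$. This is trivial when $a\le0$. For $f^0$, the difference is at most $(1-r_0)^a\le e^{-\nu a/2}$.

In a filter, the terms at lag $b$ involve words that share their last $a-b$ bits. Since $|z|\le e^{-\nu}$,
$$(1-|z|)\sum_{b\ge0}|z|^be^{\nu b/2}\le\frac{1-|z|}{1-|z|^{1/2}}\le2.$$
So filtering multiplies the bound by at most $2$. Taking a product of at most three filters, each bounded by $1$, multiplies it by at most $3$. $\square$
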